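\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\El}{\mathbf{E}_\lambda}
\newcommand{\pE}{\widetilde{\mathbf{E}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\edges}{\operatorname{edges}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\balsep}{\textsc{BalancedSeparator}}
\newcommand{\scut}{\textsc{UniformSparsestCut}}
\allowdisplaybreaks

\title{Unbounded Lasserre Integrality Gaps for Graph Partitioning Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
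\maketitle

\begin{abstract}
Guruswami, Sinop and Zhou showed that the Lasserre hierarchy does not yield an approximation scheme for Balanced Separator or Uniform Sparsest Cut. Their integrality gaps hold for linearly many rounds but are smaller than $1.1$. We prove that the hierarchy achieves no constant factor for either problem in $N^{o(1)}$ rounds.

For every $C$ we construct unweighted bounded-degree graphs on $N$ vertices whose integrality gap is at least $C$ after $N^{\delta}$ rounds, where $\delta=\exp(-C^{O(1)})$. More generally, the gap after $r$ rounds is at least $(\log(\log N/\log r))^{\Omega(1)}$. The SDP solution is an exact bisection, while the lower bound applies to cuts of every size. The proof is unconditional and starts from a random 3-XOR instance.
\end{abstract}

\section{Introduction}

We study the following two ways of asking for a cut with few edges and two large sides.

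\begin{definition}
Let $G=(V,E)$ be a graph on $N$ vertices, and let $\edges(A,V\setminus A)$ count the edges leaving $A\subseteq V$. For $0<\tau\le 1/2$, the $\tau$ vs.\ $1-\tau$ \balsep{} problem minimizes $\edges(A,V\setminus A)$ subject to $\tau N\le|A|\le(1-\tau)N$. The \scut{} problem minimizes $\edges(A,V\setminus A)/(|A|\,|V\setminus A|)$ over nonempty proper subsets $A$.
\end{definition}

Arora, Rao and Vazirani \cite{ARV} approximate \scut{} within $O(\sqrt{\log N})$ by a semidefinite program (SDP) with triangle inequalities. They obtain the same factor for \balsep{} with some loss in balance. This SDP has an unbounded integrality gap \cite{DKSV}, and a recent preprint shows that the gap is $(\log N)^{1/2-o(1)}$ \cite{OAIgap}. Unbounded gaps survive the addition of Sherali--Adams constraints \cite{RS,KM}. The Lasserre hierarchy \cite{Las} is harder to fool: a constant number of its rounds already certifies the optimum of the instances of \cite{DKSV} up to a constant factor \cite{OZ}.

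Guruswami, Sinop and Zhou \cite{GSZ} proved the first Lasserre gaps for the two problems. These hold for $\Omega(N)$ rounds. Their gap for \balsep{} applies to $0.45<\tau<0.5$ and is below $1.1$, and their gap for \scut{} exceeds $1$ by a very small constant.

On the side of computational hardness, all constant factors were first ruled out under the Small Set Expansion Hypothesis \cite{RST}. A preprint of OpenAI \cite{OAI} now shows that every constant factor is NP-hard for \scut, with a reduction whose exponent depends on the factor. Under the Exponential Time Hypothesis, such a result predicts large gaps for polynomially many rounds. It does not by itself supply Lasserre solutions, because the reduction passes through an algebraic encoding of an entire satisfying assignment. We prove the prediction unconditionally.

\subsection{Our results}

\begin{theorem}[informal]\label{thm:bs}
For every $C>1$ and $0<\tau\le1/2$ there is $\delta>0$ such that $N^\delta$ rounds of the Lasserre hierarchy have integrality gap at least $C$ for $\tau$ vs.\ $1-\tau$ \balsep.
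\end{theorem}

\begin{theorem}[informal]\label{thm:sc}
For every $C>1$ there is $\delta>0$ such that $N^\delta$ rounds of the Lasserre hierarchy have integrality gap at least $C$ for \scut.
\end{theorem}

Both theorems hold on unweighted graphs whose degree is bounded by an absolute constant. The formal statement, Theorem~\ref{thm:main}, allows $C$ to grow with $N$. The gap tends to infinity for every $r=N^{o(1)}$, and it is $(\log\log N)^{\Omega(1)}$ for $r=2^{(\log N)^{0.99}}$.

We pay for the larger gap in the number of rounds. We do not obtain every constant gap at $\Omega(N)$ rounds, and that question remains open.

\subsection{Our techniques}

As in \cite{GSZ}, we start from the Lasserre lower bound for random 3-XOR \cite{Gri,Sch}. We use it to obtain a family of triples in which the hierarchy believes that a set of density $p$ contains about a $p^2$ fraction of the triples. For a true set the fraction is about $p^3$. This use of conjunctions goes back to Feige \cite{Fei}.

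The vertices of our graph are thresholds of \emph{scores}, which are real functions of a few variables. Almost all of the vertex weight lies on sums of many rare conjunctions, with random amplitudes at several scales. A sparse cut must respond noticeably to a few of these conjunctions. If the response respected the inclusion of a conjunction in each of its three variables, we could find a small set containing too many triples.

This plan is due to \cite{OAI}. From the outline given there we take the scores, the multiscale sums of rare predicates, and the aim of extracting an order-preserving response with controlled mean. We use no theorem of that paper. The quasirandomness of the triples takes the place of its algebraic test system and its entropy argument.

We obtain order preservation from a potential function. We reveal the scales one at a time and keep a sign function that is maximally correlated with the conditional mean of the gradient of the cut. If the response at the next scale is far from monotone relative to these signs, a refined sign function has larger correlation. The correlation is bounded, so this happens at few scales. The principle that bounded variation forces monotonicity at most scales is familiar from the work of Cheeger and Kleiner \cite{CK} and of Lee and Raghavendra \cite{LR}. The edge weights come from the duality between cuts and $\ell_1$ embeddings \cite{LLR}.

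\section{Lasserre SDPs}

\subsection{Lasserre SDP for graph partitioning problems}\label{sec:sdp}

We use the relaxations of \cite{GSZ}. An \emph{$r$-round solution of balance $\tau'$} consists of vectors $U_A$, for $A\subseteq V$ with $|A|\le r$, with the following properties. The inner product $\ip{U_A}{U_B}$ is nonnegative and depends only on $A\cup B$, and
\[
\|U_\emptyset\|=1,\qquad \sum_{v\in V}U_{\{v\}}=\tau'N\,U_\emptyset .
\]
The \emph{cost} of the solution is $\sum_{uv\in E}\|U_{\{u\}}-U_{\{v\}}\|^2$. For \balsep{} one minimizes the cost over $\tau'\in[\tau,1-\tau]$. For \scut{} one minimizes the cost divided by $\tau'(1-\tau')N^2$. As shown in \cite[Section~2]{GSZ}, the vector identity implies the usual lifted balance constraints. Our gaps therefore hold for the standard hierarchy as well, up to a constant factor in the number of rounds.

A \emph{pseudo-expectation of order $D$} on a Boolean cube is a linear functional $\pE$ on the functions of degree at most $2D$, such that $\pE1=1$ and $\pE P^2\ge0$ whenever $\deg P\le D$. The product of such functionals on disjoint sets of variables again has order $D$, since its moment matrix is a principal submatrix of a tensor product.

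Suppose that each $v\in V$ is assigned a $\{0,1\}$-valued function $P_v$ of degree at most $D/(2r)$, and that $\sum_vP_v=N/2$ identically. Put $P_A=\prod_{v\in A}P_v$. The matrix with entries $\pE[P_AP_B]=\pE[P_{A\cup B}^2]$ is then the Gram matrix of an $r$-round solution of balance $1/2$. Its cost is $\sum_{uv\in E}\pE(P_u-P_v)^2$.

\subsection{Lasserre gaps from 3-XOR}

Let $W$ be the disjoint union of sets $W_1,W_2,W_3$ of size $q$. A \emph{triple} is an element $e=(v_1(e),v_2(e),v_3(e))$ of $W_1\times W_2\times W_3$. For $y\in\{0,1\}^W$ and a tuple $\xi=(e_1,\dots,e_n)$ of triples, $y_\xi\in(\{0,1\}^3)^n$ lists the values of $y$ on these triples.

\begin{lemma}\label{lem:base}
Let $k\ge1$, $p=2^{-k-1}$, $\mu=p^2/2$ and $\beta=32p^{-6}$. There is a distribution $\pi_1$ on $\{0,1\}^3$ in which each bit has mean $p$, the point $111$ has mass $\mu$, and every point has mass at least $\mu$, such that the following holds.

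Let $n\ge\beta$ exceed a suitable absolute constant, let $r\ge1$, and put $q=r\lceil e^{n^2}\rceil$. Then there are a list $H$ of $m=\beta q$ triples and a pseudo-expectation $\pE$ of order $6nr$ on $\{0,1\}^W$ such that:
\begin{enumerate}
\item[(i)] For all $Y_j\subseteq W_j$ and uniformly random $e\in H$,
\[
\Pr[v_j(e)\in Y_j\text{ for }j=1,2,3]\le\prod_{j=1}^3\Pr[v_j(e)\in Y_j]+p^3 .
\]
\item[(ii)] For all but a $\mu^n$ fraction of the tuples $\xi\in H^n$, every function $\psi$ satisfies $\pE\psi(y_\xi)=\E_{z\sim\pi_1^n}\psi(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the triples independently and uniformly. By Hoeffding's inequality, except with probability $2(8e^{-4})^q$, the fraction of $H$ in every box $Y_1\times Y_2\times Y_3$ is within $p^3/4$ of its expectation. This gives (i). Except with probability $3e^{-4}$, each variable lies in at most $2\beta+\ln q+4\le2\ln q$ triples.

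Let $\alpha=(32e\beta)^{-4}$. If $s$ triples cover fewer than $7s/4$ variables, then more than $5s/4$ of their entries repeat an earlier entry. For $s\le\alpha q$, this happens for some $s$ triples with probability at most
\[
\binom ms2^{3s}(s/q)^{5s/4}\le\bigl(8e\beta(s/q)^{1/4}\bigr)^s\le4^{-s}.
\]
Fix $H$ avoiding all these bad events. For $J\subseteq H$, let $\partial J$ be the set of variables covered an odd number of times. If $s$ triples cover $c$ variables, at least $2c-3s$ are covered exactly once. Therefore
\begin{equation}\label{eq:bdry}
|\partial J|\ge\max\{2,|J|/2\}\qquad\text{for }1\le|J|\le\alpha q .
\end{equation}

We now follow \cite{Gri,Sch}. Put $D=\lfloor\alpha q/8\rfloor$. For $x\in\{\pm1\}^W$ and $|I|\le2D$, give $\prod_{v\in I}x_v$ the value $1$ if $I=\partial J$ for some $J$ with $|J|\le\alpha q/2$, and the value $0$ otherwise. For sets of size at most $D$, write $I\sim I'$ if $I\triangle I'$ has value $1$. Suppose $J$ and $J'$ witness $I\sim I'$ and $I'\sim I''$. Then \eqref{eq:bdry} gives $|J\triangle J'|\le4D\le\alpha q/2$, so $I\sim I''$. The moment matrix is thus a direct sum of all-ones blocks, and we have a pseudo-expectation of order $D$.

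Call $\xi$ \emph{scattered} if no connected set of at most $6n$ triples of $H$ meets two of its entries. The fraction of tuples that are not scattered is at most $n^2(6\ln q)^{6n+1}/q\le n^{-n}\le\mu^n$. Let $\xi$ be scattered, and suppose $\partial J\subseteq\bigcup_ie_i$ with $|J|\le\alpha q/2$. Then $|J|\le6n$. Each component $J'$ of $J$ has its boundary inside a single $e_i$, and this boundary has size at least two. Hence $|\partial(J'\triangle\{e_i\})|\le1$, which forces $J'=\{e_i\}$. So the moments on $\xi$ are those of $n$ independent uniform solutions of $x_1x_2x_3=1$.

Take the product of $k$ copies $x^1,\dots,x^k$ of this pseudo-expectation and one truly uniform vector $x^0$. Set $y_v=\prod_{l=0}^k(1+x^l_v)/2$. The induced functional has order at least $\lfloor D/(k+1)\rfloor\ge6nr$. On a scattered tuple it is the $n$th power of a distribution $\pi_1$. All three variables of a triple equal $1$ in all of $x^1,\dots,x^k$ with probability $4^{-k}=8\mu$, and in that event their $y$-values are uniform. The stated properties of $\pi_1$ follow.
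\end{proof}

\section{Gaps for \balsep}

\begin{theorem}\label{thm:main}
There are absolute constants $c,d$ with the following property. For every $C\ge2$, every integer $r\ge2$ and every even $N\ge r^{\exp(C^c)}$, there are a simple $N$-vertex graph of maximum degree at most $d$ and a number $\eta>0$ such that:
\begin{enumerate}
\item[(a)] there is an $r$-round solution of balance $1/2$ and cost at most $\eta$;
\item[(b)] every $A\subseteq V$ satisfies $\displaystyle\edges(A,V\setminus A)\ge C\eta\cdot\frac{4|A|\,|V\setminus A|}{N^2}$.
\end{enumerate}
In particular, for every $0<\tau\le1/2$ the $r$-round gap for $\tau$ vs.\ $1-\tau$ \balsep{} is at least $4\tau(1-\tau)C$.
\end{theorem}

This implies Theorem~\ref{thm:bs}. Section~\ref{sec:red} constructs a multigraph with a probability distribution on its vertices. Sections~\ref{sec:comp} and~\ref{sec:sound} prove its completeness and soundness. Section~\ref{sec:deg} removes the weights, bounds the degree and finishes the proof.

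\subsection{Reduction}\label{sec:red}

\paragraph{Parameters.}
Let $\eps$ be a sufficiently small power of $1/2$. Eventually we take $\eps=\Theta(1/C)$. All implied constants are absolute. Put
\[
p=\eps^{64},\qquad\mu=p^2/2,\qquad S=\eps^{-4}/\mu,\qquad R=S^3,\qquad\Gamma=(2^{20}R)^S .
\]
There are $S$ \emph{scales}. Scale $s$ has amplitude $a_s=\Gamma^{-4s}$ and a set $I_s$ of $n_s=\eps^4/a_s^2$ \emph{slots}. Number the slots $1,\dots,n$ in order of scale, and write $a(i)=a_s$ for $i\in I_s$. Then
\begin{equation}\label{eq:par}
n_sa_s^2\mu=1/S,\qquad\Gamma e^{-pR/4}\le1/S\le p,\qquad n\le\exp(\eps^{-O(1)}).
\end{equation}
Take $H$ and $\pE$ from Lemma~\ref{lem:base}. Let $\Omega=(\{0,1\}^3)^n$ and $\pi=\pi_1^n$. A point $z\in\Omega$ has blocks $z_i=(z_{i,1},z_{i,2},z_{i,3})$. We also write
\[
z_{i,0}=1,\qquad z_{i,*}=z_{i,1}z_{i,2}z_{i,3},
\]
and regard all of these as functions on $\Omega$.

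\paragraph{Scores.}
Let $\Psi$ be the set of the $2^{16}$ maps $\{\pm1\}\times\{0,1\}^3\to\{\pm1\}$. A \emph{gate} is a function $\Omega\to\{\pm1\}$ obtained from the constant $1$ by at most $S$ steps of the form $g\mapsto\psi(g,z_i)$, where $\psi\in\Psi$. A \emph{score} is a function
\[
f=\sum_{i=1}^n\bigl(\alpha_iz_{i,*}+\alpha_i'\,g_i\,z_{i,j_i}\bigr)
\]
with real coefficients, gates $g_i$, and $j_i\in\{0,1,2,3\}$. A score orders $\Omega$ by decreasing value, with ties broken by a fixed order. Let $\mathcal T$ consist of the initial segments of all these orders and their complements.

There are $\exp(O(n^3))$ choices of the $g_i$ and $j_i$. For each choice, the order is determined by the signs of $64^n$ linear forms in $2n$ variables, and these have at most $(2\cdot64^n+1)^{2n}$ sign patterns. Hence $|\mathcal T|\le\exp(O(n^3))$.

\paragraph{Vertices.}
For $\xi\in H^n$ and $T\in\mathcal T$, let $[\xi,T]$ be the Boolean function $y\mapsto\one[y_\xi\in T]$ on $\{0,1\}^W$. The vertex set $\mathcal U$ is the set of these functions. Two pairs that define the same function give the same vertex.

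Choose $\xi\in H^n$, $t\in[-1,1]^n$ and $\theta\in[-\eps,\eps]$ independently and uniformly, and put
\[
f^0=\sum_{i=1}^na(i)\,t_i\,z_{i,*}.
\]
Let $\mathcal D$ be the distribution of $[\xi,\{f^0>\theta\}]$. Negating $t$ and $\theta$ shows that $\mathcal D(u)=\mathcal D(\bar u)$, where $\bar u=1-u$.

\paragraph{Edges.}
A \emph{cut} is a map $F:\mathcal U\to\{0,1\}$. Define
\[
V_F=\Var_{\mathcal D}F,\qquad x_F(T,T')=\E_\xi\bigl|F[\xi,T]-F[\xi,T']\bigr| .
\]
Consider nonnegative weights $w$ on pairs of distinct members of $\mathcal T$ such that $\sum w(T,T')\pi(T\triangle T')\le1$. They form a compact set. Choose $w$ in this set to maximize
\[
\kappa=\min_{F:\,V_F>0}\ \frac1{V_F}\sum w(T,T')\,x_F(T,T').
\]
Put $B=|\mathcal T|^2$, $w'=\lfloor Bw\rfloor+1$ and $E_0=Bm^n$. For each $\xi$ and each pair $\{T,T'\}$, add $w'(T,T')$ edges between $[\xi,T]$ and $[\xi,T']$, discarding loops. Call the resulting multigraph $\mathcal M$. It is connected, because every $[\xi,\emptyset]$ is the zero function. Since every point of $\Omega$ has mass at least $\mu^n$,
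\begin{equation}\label{eq:w}
\sum w'(T,T')\pi(T\triangle T')\le2B,\qquad\sum w'(T,T')\le2B\mu^{-n}.
\end{equation}

\subsection{Completeness: good SDP solution}\label{sec:comp}

Each vertex of $\mathcal M$ is itself a function of $y$ of degree at most $3n$.

\begin{lemma}[Completeness]\label{lem:comp}
$\sum_{uu'\in E(\mathcal M)}\pE(u-u')^2\le4E_0$.
\end{lemma}

\begin{proof}
Consider an edge arising from $\xi,T,T'$. Then $(u-u')^2=\one[y_\xi\in T\triangle T']$. If $\xi$ satisfies Lemma~\ref{lem:base}(ii), this has pseudo-expectation $\pi(T\triangle T')$. For any other $\xi$ the pseudo-expectation is at most $1$, since $1-(u-u')^2$ equals its own square. By \eqref{eq:w}, the sum is at most $m^n(2B+\mu^n\cdot2B\mu^{-n})=4E_0$.
\end{proof}

\subsection{Soundness: bound for integral solutions}\label{sec:sound}

\begin{lemma}[Soundness]\label{lem:sound}
We have $\kappa=\Omega(1/\eps)$. Consequently, every cut $F$ separates at least $\Omega(E_0V_F/\eps)$ edges of $\mathcal M$.
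\end{lemma}

By linear programming duality, $1/\kappa$ is the supremum of $\sum_F\lambda_FV_F$ over all $\lambda\ge0$ satisfying
\begin{equation}\label{eq:dual}
\sum_F\lambda_F\,x_F(T,T')\le\pi(T\triangle T')\qquad(T,T'\in\mathcal T).
\end{equation}
Fix such a $\lambda$. We must prove that $\sum_F\lambda_FV_F=O(\eps)$. Below, $\E$ is expectation for a fixed cut, and $\El=\sum_F\lambda_F\E$. We never assume that $\lambda$ has total mass one. We write $x_+=\max(x,0)$ and $x_-=\max(-x,0)$, and $\ip\cdot\cdot$ is the unweighted inner product on $\mathbb R^\Omega$.

\subsubsection{The gradient of a cut}

Put $\Lambda=1/(2\eps)$. Given $F$ and $\xi$, define the truncated Lov\'asz extension
\[
\Phi(f)=\Lambda\int_{-\eps}^{\eps}F[\xi,\{f>\theta\}]\,d\theta .
\]
Because vertices are functions, $\Phi$ has the following \emph{locality} property. If $f$ does not depend on the block $z_i$, then $\Phi(f)$ does not depend on $e_i$. If $f$ depends on that block only through $z_{i,j}$, where $j\in\{1,2,3\}$, then $\Phi(f)$ depends on $e_i$ only through $v_j(e_i)$.

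Let $T_z$ be the set of points preceding $z$ in the order given by $f$, and set
\[
\nu_f(z)=\Lambda\,\one[|f(z)|<\eps]\,\bigl(F[\xi,T_z\cup\{z\}]-F[\xi,T_z]\bigr).
\]
Telescoping gives $\Phi(f)=F[\xi,\emptyset]+\sum_z(F[\xi,T_z\cup\{z\}]-F[\xi,T_z])\Pr_\theta[f(z)>\theta]$. Along a segment of scores, $\Phi$ is continuous and the order changes finitely many times. Therefore
\begin{equation}\label{eq:ftc}
\Phi(f+h)-\Phi(f)=\int_0^1\ip{\nu_{f+uh}}h\,du .
\end{equation}
Let $f,f'$ be random scores and let $\varphi\ge0$ be a random function on $\Omega$. If these are jointly independent of $\xi$ and do not depend on $F$, then \eqref{eq:dual} gives
\begin{equation}\label{eq:lip}
\El|\Phi(f)-\Phi(f')|\le\Lambda\,\E\ip\pi{|f-f'|},\qquad
\El\ip{|\nu_f|}\varphi\le\Lambda\,\E\ip\pi\varphi .
\end{equation}
We will also use that a binomial variable $Y$ satisfies
\begin{equation}\label{eq:bin}
\E(Y-2\E Y)_+\le\E e^{Y-2\E Y}\le e^{(e-3)\E Y}\le e^{-\E Y/4}.
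\end{equation}

\subsubsection{Probes}

We perturb $f^0$ in a few random slots. Let $\Theta=\{\pm1\}\times\{0,1,2,3\}$, and define sets of \emph{names} by
\[
|\mathcal G_0|=1,\qquad\mathcal G_s=\mathcal G_{s-1}\times\Theta\times\{1,\dots,2R\}\times\Psi .
\]
Then $|\mathcal G_s|\le\Gamma$ for $s\le S$. Independently, each slot $i\in I_s$ receives at most one \emph{mark} from $\mathcal G_{s-1}\times\Theta$, each mark having probability $R/n_s$. A marked slot is a \emph{probe}. Each slot also receives an independent uniform $u_i\in[0,1]$. The \emph{data} of slot $i$ are $e_i$, $t_i$, $u_i$ and its mark, if any.

The marks determine a gate $g_\gamma$ for each name $\gamma$. The name in $\mathcal G_0$ gets the constant $1$. The name $(\gamma,\omega,l,\psi)\in\mathcal G_s$ gets $\psi(g_\gamma,z_i)$, where $i$ is the $l$th slot of $I_s$ marked $(\gamma,\omega)$. If there is no such slot, it gets $g_\gamma$. Thus the gates named by $\mathcal G_s$ read only the blocks of probes at scales up to $s$.

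For each probe $i\in I_s$, with mark $(\gamma,(b,j))$, replace the $i$th term of $f^0$ by
\[
a_s\bigl((1-u_i)\,t_i\,z_{i,*}+u_i\,b\,g_\gamma\,z_{i,j}\bigr).
\]
From now on $f$ denotes the resulting score, and $\nu=\nu_f$. Let $f^s$ be the score in which only the replacements at scales up to $s$ are made. Then $\|f-f^s\|_\infty\le Z_s$, where $Z_s$ is twice the sum of the amplitudes of the probes at later scales. A scale has at most $8\Gamma R$ probes in expectation. With $a_0=1$, we get
\begin{equation}\label{eq:Z}
\E Z_s\le32\Gamma R\,a_s\Gamma^{-4}\le a_s\Gamma^{-2}\qquad(0\le s\le S).
\end{equation}
The variable $Z_s$ is independent of the data at scales up to $s$.

\subsubsection{No large response on a small set of triples}

Let $i\in I_s$, and let $f^s_{-i}$ be $f^s$ without its $i$th term. This score depends neither on the block $z_i$ nor on the data of slot $i$. The \emph{context} of $i$ consists of $F$ and the data of all other slots at scales up to $s$. For a fixed context, define
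\[
\phi_i(e_i,h)=\E_{\text{later scales}}\,\Phi(f^s_{-i}+a_sh),\qquad
d_i=\phi_i(e_i,t_iz_{i,*})-\phi_i(e_i,0).
\]
We call $d_i$ the \emph{response} to slot $i$. By \eqref{eq:lip},
\begin{equation}\label{eq:d}
\El|d_i|\le\Lambda a_s\mu .
\end{equation}
Hence $\sum_ia(i)\El|d_i|\le\Lambda$. The next lemma says that little of this sum can come from events of probability comparable to $\mu$.

\begin{lemma}\label{lem:resp}
For each $i$, let $\mathcal H_i$ be an event determined by the context of $i$ and by $(e_i,t_i)$. Suppose that its probability is at most $\eps^{-12}\mu$ in every context. Then
\[
\sum_ia(i)\,\El\bigl[\one_{\mathcal H_i}|d_i|\bigr]=O(\eps^4\Lambda).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a potential.}
Let $\bar\nu_s$ be the average of $\nu$ over the data at scales later than $s$. Choose $\gamma_s\in\mathcal G_s$ maximizing $\ip{\bar\nu_s}{g_{\gamma_s}}$, with a fixed rule for ties. Put
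\[
\sigma_s=g_{\gamma_s},\qquad L_s=\El\ip{\bar\nu_s}{\sigma_s}.
\]
By \eqref{eq:lip}, $|L_s|\le\Lambda$. The name $\gamma_{s-1}$ and the gate $\sigma_{s-1}$ depend only on $F$ and the data at scales before $s$. In particular, $L_{s-1}=\El\ip{\bar\nu_s}{\sigma_{s-1}}$.

Fix $s\ge1$ and write $\sigma=\sigma_{s-1}$. Viewing $\bar\nu_s$ as a signed measure, define the \emph{defect} of $i\in I_s$ by
\[
\df_i=\sum_{\varsigma\in\{\pm1\}}\ \sum_{\zeta\in\{0,1\}^3}\bigl(\varsigma\cdot\bar\nu_s\{z:\sigma(z)=\varsigma,\ z_i=\zeta\}\bigr)_- .
\]
Then $\df_i\le\|\bar\nu_s\|_1$ and $\max_{\psi\in\Psi}\ip{\bar\nu_s}{\psi(\sigma,z_i)}=\ip{\bar\nu_s}\sigma+2\df_i$.

Let $P(\gamma,\omega)$ be the set of slots of $I_s$ marked $(\gamma,\omega)$, and put $P_\omega=P(\gamma_{s-1},\omega)$. The gate $\sigma$ has a name in $\mathcal G_s$. So does every $\psi(\sigma,z_i)$ with $i$ among the first $2R$ members of $P_\omega$. Therefore
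\[
\frac1R\sum_{i\in P_\omega}\df_i\le\ip{\bar\nu_s}{\sigma_s-\sigma}+\|\bar\nu_s\|_1\sum_{\gamma}\bigl(|P(\gamma,\omega)|-2R\bigr)_+ .
\]
The last sum depends only on the marks, and $|P(\gamma,\omega)|$ is binomial with mean $R$. Jensen's inequality, \eqref{eq:lip}, \eqref{eq:bin} and \eqref{eq:par} give
\begin{equation}\label{eq:def}
\El\,\frac1R\sum_{i\in P_\omega}\df_i\le L_s-L_{s-1}+\Lambda/S .
\end{equation}

Put $p_0=1$ and $p_1=p_2=p_3=p$. In the same way, pointwise on $\Omega$,
\[
\frac1R\sum_{i\in P_\omega}z_{i,j}\le2p_j+\sum_\gamma\Bigl(\sum_{i\in P(\gamma,\omega)}z_{i,j}-2p_jR\Bigr)_+ .
\]
The right side is a function on $\Omega$ determined by the marks. For random marks and $z\sim\pi$, each inner sum is binomial with mean $p_jR$. Hence
\begin{equation}\label{eq:cal}
\El\,\frac1R\sum_{i\in P_\omega}\ip{|\bar\nu_s|}{z_{i,j}}\le3\Lambda p_j .
\end{equation}

\emph{Step 2: comparing a triple with its variables.}
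For $i\in I_s$ and $\omega=(b,j)$, put
\[
h=b\sigma z_{i,j}-t_iz_{i,*},\qquad
\delta_{i,\omega}=\phi_i(e_i,b\sigma z_{i,j})-\phi_i(e_i,t_iz_{i,*}).
\]
Force slot $i$ to carry the mark $(\gamma_{s-1},\omega)$. Apply \eqref{eq:ftc} to $f$ as $u_i$ runs from $0$ to $1$, and average over the later scales. This gives
\begin{equation}\label{eq:path}
\delta_{i,\omega}=a_s\int_0^1\ip{\bar\nu_s}h\,du_i+\mathrm{err},\qquad\El|\mathrm{err}|\le2\Lambda a_s/\Gamma ,
\end{equation}
where $\bar\nu_s$ is evaluated with the forced mark. The error comes from replacing $f$ by $f^s$ at the two endpoints. With a fixed name in place of $\gamma_{s-1}$, it is at most $2\Lambda\E Z_s$ by \eqref{eq:lip}. Summing over all names and using \eqref{eq:Z} gives the stated bound for $\gamma_{s-1}$, which depends on $F$.

The function $h$ depends only on $(\sigma,z_i)$. Since $z_{i,*}\le z_{i,j}$, it satisfies $0\le b\sigma h\le2z_{i,j}$. Consequently
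\[
b\ip{\bar\nu_s}h\ge-2\df_i,\qquad\left|\ip{\bar\nu_s}h\right|\le2\ip{|\bar\nu_s|}{z_{i,j}} .
\]
Given $F$ and all other random choices, the event $i\in P_\omega$ has probability $R/n_s$. An expectation with the forced mark is therefore $n_s/R$ times the ordinary expectation with the factor $\one[i\in P_\omega]$ inserted. Averaging \eqref{eq:path} over $i$ and using \eqref{eq:def} and \eqref{eq:cal}, we obtain
\begin{align}
\avg_{i\in I_s}\El(b\,\delta_{i,\omega})_-&\le2a_s\bigl(L_s-L_{s-1}+2\Lambda/S\bigr),\label{eq:mono}\\
\avg_{i\in I_s}\El|\delta_{i,\omega}|&\le7a_s\Lambda p_j .\label{eq:size}
\end{align}

For $j\in\{0,1,2,3\}$, define
\[
\rho_{i,j}=\sum_{b=\pm1}\bigl|\phi_i(e_i,b\sigma z_{i,j})-\phi_i(e_i,0)\bigr|
=\sum_{b=\pm1}\bigl|d_i+\delta_{i,(b,j)}\bigr| .
\]
By \eqref{eq:d} and \eqref{eq:size},
\begin{equation}\label{eq:rho}
\avg_{i\in I_s}\El\rho_{i,j}\le16a_s\Lambda p_j .
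\end{equation}
Choose $b$ with $bd_i=|d_i|$. Then $|d_i|=b(d_i+\delta_{i,(b,j)})-b\,\delta_{i,(b,j)}$ for every $j$, so
\begin{equation}\label{eq:sand}
|d_i|\le\min_{0\le j\le3}\rho_{i,j}+\sum_{(b,j)\in\Theta}(b\,\delta_{i,(b,j)})_- .
\end{equation}

\emph{Step 3: quasirandomness.}
Fix the context of $i$. This fixes $\sigma$, which does not read $z_i$, and leaves $e_i$ uniform in $H$. By locality, $\rho_{i,0}$ is a constant and $\rho_{i,j}$ is a function of $v_j(e_i)$ for $j=1,2,3$. Put
\[
\bar\rho_i=\rho_{i,0}+p^{-1}\sum_{j=1}^3\E_{e_i}\rho_{i,j}.
\]
For $j\ge1$, Markov's inequality gives $\Pr[\rho_{i,j}>p^{1/4}\bar\rho_i]\le p^{3/4}$. By Lemma~\ref{lem:base}(i), these three events occur together with probability at most $p^{9/4}+p^3\le4p^{1/4}\mu$. When they do, we bound the minimum by $\rho_{i,0}\le\bar\rho_i$. Thus
\[
\E_{e_i,t_i}\bigl[\one_{\mathcal H_i}\min_j\rho_{i,j}\bigr]\le(\eps^{-12}+4)\,p^{1/4}\mu\,\bar\rho_i\le5\eps^4\mu\,\bar\rho_i .
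\]
By \eqref{eq:rho}, $\avg_{i\in I_s}\El\bar\rho_i\le64a_s\Lambda$. Combining this with \eqref{eq:sand}, \eqref{eq:mono} and $n_sa_s^2=\eps^4=1/(S\mu)$ yields
\[
\sum_{i\in I_s}a_s\El\bigl[\one_{\mathcal H_i}|d_i|\bigr]\le\frac{320\eps^4\Lambda}S+16\eps^4\Bigl(L_s-L_{s-1}+\frac{2\Lambda}S\Bigr).
\]
The sum over $s$ telescopes, and $L_S-L_0\le2\Lambda$.
\end{proof}

\subsubsection{From variance to responses}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Let $X_i=(e_i,t_i)$ and $G=\Phi(f^0)$. For fixed $F$, this is a function of $X_1,\dots,X_n$ with values in $[0,1]$. It is symmetric in the slots of each scale, since permuting them does not change the vertex $[\xi,\{f^0>\theta\}]$.

For $z\sim\pi$ and random $t$, the variable $f^0(z)$ has variance $1/3$. It is a sum of independent centered terms bounded by $a_1\le\eps$. The Berry--Esseen theorem gives $\Pr[|f^0(z)|\le\eps]=O(\eps)$. By \eqref{eq:dual}, this probability bounds $\El\Var_\theta F[\xi,\{f^0>\theta\}]$. Hence
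\[
\sum_F\lambda_FV_F\le\mathcal V+O(\eps),\qquad\text{where }\mathcal V=\sum_F\lambda_F\Var G .
\]
It remains to show that $\mathcal V=O(\eps)$.

\emph{Step 1: a stopped martingale.}
Fix $F$. Let $\Delta'_i=\E[G\mid X_{\le i}]-\E[G\mid X_{<i}]$, and let $G_s$ be the conditional mean of $G$ given the $X_i$ at scales up to $s$. Call $i\in I_s$ \emph{loud} if $\Var(G_s\mid X_{<i})>\mu$. Let $K_i$ count the scales containing a loud slot among $1,\dots,i$. Put $Q_i=\sum_{l\le i}\E_{t_l}(\Delta'_l)^2$, where $\E_{t_l}$ averages over $t_l$ alone.

We have $\E Q_n=\Var G$. Conditioning at the first loud slot of scale $s$ shows that such a slot exists with probability at most $\E(G_s-G_{s-1})^2/\mu$. Thus $\E K_n\le\Var G/\mu$.

Call $i$ \emph{active} if $Q_{i-1}\le1$ and $K_i\le1/\mu$. This is determined by $X_{<i}$, and the active slots form an initial segment. Set $\Delta_i=\Delta'_i\one[i\text{ active}]$ and $G^*=\sum_i\Delta_i$. Then, pointwise,
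\begin{equation}\label{eq:stop}
|G^*|\le1,\qquad|\Delta_i|\le1,\qquad\sum_i\E_{t_i}\Delta_i^2\le2 .
\end{equation}
By Markov's inequality, some slot is inactive with probability at most $2\Var G$. The conditional variance of $G$ at the time of stopping is at most $1/4$. Hence $\E[G^*G]\ge\frac12\Var G$. Using \eqref{eq:lip} and \eqref{eq:Z} to replace $f^0$ by $f$, we get
\[
\mathcal V/2\le\sum_i\El[\Delta_i\Phi(f)]+\Lambda\Gamma^{-2}.
\]

\emph{Step 2: isolating one slot.}
The average of $\Delta_i$ over $X_i$ is zero. In the $i$th summand we may therefore subtract from $\Phi(f)$ anything that does not depend on $X_i$.

If $i\in I_s$ is a probe, subtract $\Phi(f^s_{-i})$. Since $\|f-f^s_{-i}\|_\infty\le a_s+Z_s$, the probes contribute at most $\Lambda\sum_s16\Gamma Ra_s\le\Lambda\Gamma^{-2}$ in total. If $i$ is not a probe, no gate reads $z_i$, so by locality we may subtract $\Phi(f-a_st_iz_{i,*})$. With
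\[
D_i=\one[i\text{ is not a probe}]\,\bigl(\Phi(f)-\Phi(f-a(i)t_iz_{i,*})\bigr),
\]
we obtain
\begin{equation}\label{eq:cov}
\mathcal V/2\le\sum_i\El[\Delta_iD_i]+2\Lambda\Gamma^{-2}.
\end{equation}
As $t_i$ is uniform on $[-1,1]$, \eqref{eq:ftc} gives $|D_i|\le2a(i)\E_{t_i}\ip{|\nu|}{z_{i,*}}$. Thus every nonnegative random variable $Y$ satisfies
\begin{equation}\label{eq:weight}
\El[Y|D_i|]\le2a(i)\,\El\bigl[(\E_{t_i}Y)\ip{|\nu|}{z_{i,*}}\bigr].
\end{equation}

\emph{Step 3: five cases.}
Split the $i$th summand of \eqref{eq:cov} according to the first of the following cases that occurs.
\begin{enumerate}
\item $|\Delta_i|>\eps^{-2}a(i)$. Use \eqref{eq:weight} with $Y=\eps^2\Delta_i^2/a(i)$. By \eqref{eq:stop}, the total contribution is at most $4\eps^2\El\|\nu\|_1\le4\eps^2\Lambda$.

\item $|\Delta_i|\le\eps^2a(i)$. By \eqref{eq:weight} and \eqref{eq:lip}, the total is at most $2\eps^2\Lambda\sum_ia(i)^2\mu=2\eps^2\Lambda$.

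\item Slot $i$ is among the last $\eps^4n_s$ slots of its scale $s$. Here $|\Delta_i|\le\eps^{-2}a(i)$, so the same calculation gives $2\eps^2\Lambda$.

\item Slot $i$ is loud. It is also active, since $\Delta_i\ne0$. Neither property depends on $t_i$, and at most $1/\mu$ scales contain an active loud slot. By \eqref{eq:weight}, the total is at most
\[
\frac{2}{\eps^2\mu}\,\El\Bigl\langle|\nu|,\ \max_s\,a_s^2\sum_{i\in I_s}z_{i,*}\Bigr\rangle .
\]
By \eqref{eq:bin} and \eqref{eq:par}, the $\pi$-mean of the maximum is at most $2/S+\sum_sa_s^2\le3/S$. The total is therefore at most $6\eps^{-2}\Lambda/(\mu S)=6\eps^2\Lambda$.

\item None of the above. Call this event $\mathcal H_i$, and let $i\in I_s$. Given $X_{<i}$, the function $G_s$ is symmetric in the remaining slots of $I_s$, and there are at least $\eps^4n_s$ of them. Its centered projections onto these slots are orthogonal and have equal norms. Since $i$ is not loud,
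\[
\E[\Delta_i^2\mid X_{<i}]\le\frac{\mu}{\eps^4n_s}=\eps^{-8}\mu\,a_s^2 .
\]
On $\mathcal H_i$ we have $|\Delta_i|>\eps^2a_s$. So $\mathcal H_i$ has probability at most $\eps^{-12}\mu$ in every context, and Lemma~\ref{lem:resp} applies.

In $D_i$, replace $f$ by $f^s$, at an $\El$-cost of at most $2\Lambda a_s\Gamma^{-2}$. Averaging over the later scales then turns the difference into $d_i$ and does not affect $\Delta_i$ or $\mathcal H_i$. As $|\Delta_i|\le\eps^{-2}a_s$ on $\mathcal H_i$, the total is at most
\[
\eps^{-2}\sum_ia(i)\,\El\bigl[\one_{\mathcal H_i}|d_i|\bigr]+\frac{2\Lambda}{\eps^2\mu\Gamma^2}=O(\eps^2\Lambda).
\]
\end{enumerate}
Adding the five bounds gives $\mathcal V=O(\eps^2\Lambda)=O(\eps)$, and hence $\kappa=\Omega(1/\eps)$. Finally, a cut $F$ separates $m^n\sum w'(T,T')x_F(T,T')\ge\kappa E_0V_F$ edges of $\mathcal M$.
\end{proof}

\subsection{Constant-degree integrality gap instance}\label{sec:deg}

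We use the standard replacement of vertices by expanders, which Bonnet \cite{Bon} has also applied to the instances of \cite{OAI}. There is an absolute constant $d_0$ such that, for every $b\ge1$, some simple graph on $b$ vertices has maximum degree at most $d_0$ and edge expansion at least $1$ (see \cite{HLW}). That is, every set of $k\le b/2$ vertices has at least $k$ outgoing edges.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:sound}, we can choose $\eps=\Theta(1/C)$ so that every cut $F$ separates at least $64CE_0V_F$ edges of $\mathcal M$. Put $\eta=4E_0$ and $N_0=|\mathcal U|+4|E(\mathcal M)|$. Both $N_0$ and $E_0$ are at most $m^n\exp(O(n^3))\le r^{O(n^3)}$. By \eqref{eq:par}, a large enough absolute constant $c$ ensures that
\[
N\ge128\,CE_0N_0 .
\]

Replace each $u\in\mathcal U$ by a cloud of
\[
1+\deg u+\deg\bar u+\lfloor(N-N_0)\mathcal D(u)\rfloor
\]
vertices. The clouds of $u$ and $\bar u$ have equal size. So the total falls short of $N$ by an even number, which is smaller than $|\mathcal U|$. Divide the missing vertices equally between one pair of complementary clouds. For every $\mathcal U'\subseteq\mathcal U$, the clouds of $\mathcal U'$ now hold at most $N\mathcal D(\mathcal U')+2N_0$ vertices.

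Place an expander on each cloud. Realize each edge of $\mathcal M$ as an edge between the two corresponding clouds, using each vertex at most once. The resulting graph is simple and connected, and its degree is at most $d=d_0+1$.

For (a), assign the function $u$ to every vertex in the cloud of $u$. These functions have degree at most $3n$. They sum to $N/2$ identically, because $u+\bar u=1$. Section~\ref{sec:sdp} gives an $r$-round solution of balance $1/2$. Edges inside clouds cost nothing, so Lemma~\ref{lem:comp} bounds the cost by $\eta$.

For (b), let $A$ be a nonempty proper subset and put $\ell=\edges(A,V\setminus A)\ge1$. Let $F$ put each cloud on the side containing most of its vertices, breaking ties arbitrarily, and let $k$ vertices change sides. The set $A$ cuts at least $k$ edges inside clouds. Moving the $k$ vertices affects at most $k$ edges between clouds. Hence $\ell\ge k$ and $\ell\ge64CE_0V_F$. One side of $F$ has $\mathcal D$-mass at most $2V_F$, so
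\[
\frac{|A|\,|V\setminus A|}N\le\min\{|A|,|V\setminus A|\}\le k+2NV_F+2N_0
\le\ell\Bigl(1+\frac N{32CE_0}+2N_0\Bigr)\le\frac{\ell N}{16CE_0}.
\]
Since $\eta=4E_0$, this is (b).
\end{proof}

\section{Gaps for \scut}

Theorem~\ref{thm:main}(b) covers sets of all sizes, so the same graphs serve for \scut.

\begin{theorem}\label{thm:scut}
There is an absolute constant $c$ with the following property. Let $r\ge2$, and let $N\ge r^{\exp(2^c)}$ be even. Then there is a simple $N$-vertex graph of bounded degree on which the $r$-round Lasserre relaxation of \scut{} has integrality gap at least
\[
\Bigl(\ln\frac{\ln N}{\ln r}\Bigr)^{1/c}.
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} with $C$ equal to the displayed quantity. By (a), the relaxation has value at most $4\eta/N^2$. By (b), every cut has sparsity at least $4C\eta/N^2$.
\end{proof}

Taking $r=\lfloor N^\delta\rfloor$ with $\delta=\exp(-C^c)$, for $C\ge2$, proves Theorem~\ref{thm:sc}.

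\paragraph{Remark.}
The loss in the number of rounds comes from sampling the $n$ triples independently, which multiplies the size of the graph by $m^n$. Step~3 of Lemma~\ref{lem:resp} relies on this independence: once its context is fixed, a slot still ranges over all of $H$. We do not know whether $\delta$ can be made independent of $C$. In the other direction, $N/2^{\Omega(C^2)}$ rounds suffice for an $O(C)$-approximation \cite{MT}.

\end{document}
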